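\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathcal R}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The diagonal slice and Bowditch's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Series, Tan and Yamashita used pleating rays to locate the Schottky groups $\langle X,Y\rangle$ with $\Tr X=\Tr Y=\Tr XY$. On the evidence of computer pictures they conjectured that this locus is also cut out by Bowditch's trace conditions on an auxiliary Markoff tree. We prove this, together with the corresponding statements for the Riley slice and for groups generated by two rotations through $2\pi/n$. The same argument proves Bowditch's conjecture: a type-preserving representation of the once punctured torus group which satisfies the $BQ$-conditions is quasifuchsian.

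\textbf{MSC classification: 30F40; 57M50}
\end{abstract}

\maketitle

\section{Introduction}

Let $\rho$ be an irreducible representation of the free group $F_2=\langle X,Y\rangle$ into $SL(2,\CC)$. The traces of all primitive elements can be computed by a simple recursion from those of $X,Y$ and $XY$. One says that $\rho$ satisfies the \emph{$BQ$-conditions} if none of these traces lies in $[-2,2]$ and only finitely many have modulus at most $2$. The conditions hold for Schottky groups and for quasifuchsian punctured torus groups. This paper concerns the converse question of when they force discreteness.

Bowditch conjectured that if $\Tr[X,Y]=-2$, then the $BQ$-conditions characterise the quasifuchsian representations \cite[Conjecture A]{Bow}. Series, Tan and Yamashita \cite{STY} examined the same question in the \emph{diagonal slice} of trace triples $(x,x,x)$. They determined the discreteness locus as the closure of a countable family of pleating rays, and found that the $BQ$-conditions hold on a much larger set. However, the group with traces $(x,x,x)$ is commensurable with the one with traces
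\begin{equation}\label{triple}
(\sqrt{2-x},\,0,\,\sqrt{x+1}).
\end{equation}
For this second triple the conditions have to be modified, by ignoring the zero and working modulo the symmetry it creates. The resulting set appeared to agree with the discreteness locus, and this was left as a conjecture in \cite[Section 5]{STY}. The same conjecture is made there for the Riley slice of groups generated by two parabolics.

We prove all three conjectures. Corollary~\ref{cor:diag} states that \emph{$(x,x,x)$ defines a Schottky group if and only if \eqref{triple} satisfies the modified $BQ$-conditions}. Thus the description in \cite{STY} by a dense family of rays is sharpened to a trace criterion which is exact at every point. This is the case $n=3$ of Theorem~\ref{thm:slice}, which treats groups generated by two rotations through $2\pi/n$ for $3\le n\le\infty$, the case $n=\infty$ being the Riley slice. Theorem~\ref{thm:bow} states that \emph{if $\Tr[X,Y]=-2\cos(2\pi/n)$, where $3\le n\le\infty$, then the $BQ$-conditions hold if and only if the representation is quasifuchsian}. For $n=\infty$ this is Bowditch's conjecture.

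Bowditch's theory was extended to arbitrary commutator trace in \cite{TWZ}. Ng and Tan \cite{NT} showed that when $\Tr[X,Y]=-2$ the conditions exclude primitive traces of modulus less than $1/2$. Lee and Xu \cite{LX} and Series \cite{Ser} proved that the conditions are equivalent to primitive stability; see \cite{CMS} for a recent survey. Pleating rays for the Riley slice were found in \cite{KS}, and the elliptic slices are discussed in \cite{EMS}. To our knowledge, all three conjectures have remained open.

Our geometrical setting is J\o rgensen's description of the Ford domain of a punctured torus group by chains of isometric circles \cite{J3}, as worked out by Akiyoshi, Sakuma, Wada and Yamashita \cite{ASWY}. Chains with elliptic commutator occur in \cite{J2} and in the work of Akiyoshi \cite{Ak}. In \cite{J3,ASWY} the Ford domain is found by deforming a group already known to be discrete, a method which cannot reach a hypothetical second component of Bowditch's set. The new step here replaces the deformation by a count. We show that the Markoff tree contains a finite number $k\ge1$ of disjoint paths, each a candidate for the combinatorics of the Ford domain, and that at most $k-1$ of them can fail. The idea of descending along arrows on the tree is Bowditch's, although our arrows compare radii of circles rather than traces.

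Section~\ref{sec:markoff} collects what we need about the Markoff tree and about limits of Kleinian groups. In Section~\ref{sec:circles} we attach a chain of circles and a real interval to each vertex of the tree. Section~\ref{sec:discrete} contains the count and the construction of a fundamental polyhedron for generic parameters. The theorems are deduced in Section~\ref{sec:main}.

\section{Markoff maps and limits of groups}\label{sec:markoff}

\subsection{The Markoff tree}
Let $\TT$ be the trivalent tree dual to the Farey tessellation, and identify its set $\Omega$ of complementary regions with $\QQ\cup\{\infty\}$. A \emph{Markoff map} with invariant $\mu$ is a function $\phi\colon\Omega\to\CC$ such that
\[
\phi(X)^2+\phi(Y)^2+\phi(Z)^2-\phi(X)\phi(Y)\phi(Z)=\mu
\]
whenever $X,Y,Z$ meet at a vertex, and $\phi(Z)+\phi(W)=\phi(X)\phi(Y)$ whenever $Z,W$ lie at the two ends of the edge $X\cap Y$. We say that crossing this edge \emph{replaces} $Z$ by $W$. Markoff maps record the traces of primitive elements under representations of $F_2$ with commutator trace $\mu-2$, see \cite{Bow,TWZ}.

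Put $\Omega_*=\QQ\cap[0,1]$, and let $\Sigma$ be $\Omega$ or $\Omega_*$. We say that $\phi$ is \emph{$BQ$ on $\Sigma$} if $\phi(\Sigma)$ misses $[-2,2]$ and $|\phi|\le2$ at only finitely many points of $\Sigma$.

For $3\le n\le\infty$ set
\[
\psi=2\pi/n,\qquad \omega=e^{i\psi},\qquad \mu_n=4\sin^2(\pi/n).
\]
Let $\phi_{n,x}$ be a Markoff map with
\[
\phi_{n,x}(1/0)=0,\quad \phi_{n,x}(0/1)^2=2-x,\quad \phi_{n,x}(1/1)^2=x-2+\mu_n .
\]
Its invariant is $\mu_n$, and for $n=3$ it is given by \eqref{triple}. Its square is independent of the choice of roots and is invariant under $r\mapsto-r$ and $r\mapsto r+2$. The modified Bowditch set of \cite{STY} is therefore
\[
\B_n=\{x\in\CC:\phi_{n,x}\text{ is $BQ$ on }\Omega_*\}.
\]
Induction on the denominator shows that, for $r/s\in\Omega_*$ in lowest terms,
\begin{equation}\label{degree}
|\phi_{n,x}(r/s)|\sim|x|^{s/2}\quad\text{as }x\to\infty.
\end{equation}

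For $\Sigma=\Omega$ the next lemma is in \cite{Bow,TWZ}. We give a version of the argument which also covers $\Omega_*$.

\begin{lemma}\label{lem:proper}
Let $0\le\mu<4$ and let $\phi$ be $BQ$ on $\Sigma$. Then $\{X\in\Sigma:|\phi(X)|\le C\}$ is finite for every $C$. Every Markoff map close enough to $\phi$, whatever its invariant, is $BQ$ on $\Sigma$.
\end{lemma}

\begin{proof}
Call a Farey interval with ends $X,Y$ and mediant $W$ \emph{escaping} if $|\phi(X)|,|\phi(Y)|>2$ and $|\phi(W)|>|\phi(X)\phi(Y)|/2$. This condition is open, and by the edge relation it passes to the two subintervals. So on an escaping interval $|\phi|$ tends to infinity and takes its minimum at an end.

Let $X\in\Sigma$ and write $\phi(X)=\lambda+\lambda^{-1}$ with $|\lambda|>1$. The consecutive neighbours $Y_k$ of $X$ have values $a\lambda^k+b\lambda^{-k}$, where $ab=(\phi(X)^2-\mu)/(\phi(X)^2-4)\ne0$. These values tend to infinity, and the intervals $[Y_k,Y_{k+1}]$ are escaping for large $|k|$, uniformly for maps near $\phi$. Together with $X$ they form a neighbourhood of $X$.

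Now take the nested Farey intervals about an irrational point of $\overline\Sigma$. Eventually their ends have $|\phi|>2$. If none is escaping, we obtain a ray in $\TT$ along which each region is replaced by one with no larger value of $|\phi|$. Since $\mu\ne4$, every such ray meets a region with $|\phi|<2$ \cite[Lemma 3.11]{TWZ}, a contradiction. Both assertions now follow from compactness of $\overline\Sigma\subset\RR\cup\{\infty\}$.
\end{proof}

\subsection{Background on Kleinian groups}
We use the following results about finitely generated subgroups of $PSL(2,\CC)$.

\begin{itemize}
\item[(K1)] If the generators of a sequence of non-elementary discrete groups converge, the limit group is non-elementary and discrete. If the groups are the images of faithful representations of a fixed group, the limit representation is faithful \cite{J1,JK}.
\item[(K2)] In a holomorphic family of non-elementary discrete faithful representations over a polydisk, all with the same parabolic elements, any two are quasiconformally conjugate \cite{Bers,Sul}.
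\item[(K3)] A discrete group with a finite sided convex fundamental polyhedron is geometrically finite. This property is invariant under commensurability and quasiconformal conjugacy. Such a group has finitely many conjugacy classes of loxodromics of bounded trace, and its small deformations which keep parabolics parabolic are quasiconformal. A discrete, faithful, geometrically finite representation of a Fuchsian lattice with the same parabolic elements is quasifuchsian. See \cite{Mar,MT}.
\item[(K4)] The parameters for which two parabolics generate a free discrete group of rank two form the closure of the Riley slice, and the Riley slice is the exterior of a Jordan curve \cite{OM}.
\end{itemize}

\begin{lemma}\label{lem:dense}
Let $\rho_s$ be a holomorphic family of representations of a finitely generated group over a connected complex manifold. Suppose that $\rho_{s_0}$ is discrete, faithful and non-elementary, and that its parabolic elements have constant squared trace in the family. Suppose also that the image of $\rho_s$ is discrete and geometrically finite for $s$ in a residual subset of an open set $W$. Then for every $s\in W$, $\rho_s$ is discrete, faithful and geometrically finite, with the same parabolic elements as $\rho_{s_0}$.
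\end{lemma}

\begin{proof}
Each non-trivial element is killed only on a proper analytic subset, so faithfulness is a residual property. By (K1), $\rho_s$ is discrete and faithful throughout $W$. An element with non-constant squared trace is nowhere parabolic on $W$, since otherwise it would be elliptic of infinite order at nearby parameters. Every other element has the same type as at $s_0$. Now apply (K2) and (K3).
\end{proof}

\section{Involutions, circles and intervals}\label{sec:circles}

Let $v_*$ be the vertex at which $0/1$, $1/1$ and $U=1/0$ meet. Let $\TT_*$ be the subtree spanned by $v_*$ and the vertices whose three regions all lie in $\Omega_*$. In $\TT_*$ the vertex $v_*$ has valency one and the others have valency three. We treat two cases together.

\begin{itemize}
\item[(A)] $3\le n\le\infty$, and $\phi$ has invariant $\mu_n$ and is $BQ$ on $\Sigma=\Omega$. We put $T=\TT$.
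\item[(B)] $3\le n<\infty$, and $\phi=\phi_{n,x}$ with $x\in\B_n$ and $\Im x<0$. We put $\Sigma=\Omega_*$ and $T=\TT_*$.
\end{itemize}

\subsection{The group generated by three involutions}\label{sec:inv}
The following construction is standard, see \cite{J3} and \cite[Chapter 2]{ASWY}. An irreducible pair in $SL(2,\CC)$ can be written as $P_2P_1,\ P_1P_0$ with $P_j\in SL(2,\CC)$ of trace zero. Put
\[
K=P_2P_1P_0,\qquad P_{j+3}=KP_jK^{-1}\quad(j\in\ZZ).
\]
Then $P_{j+2}P_{j+1}P_j=K$ for every $j$, and $(\Tr K)^2=4-\mu$. We write $\Gamma$ for the image of $\langle P_0,P_1,P_2\rangle$ in $PSL(2,\CC)$.

Each vertex of $\TT$ carries such a sequence, defined up to signs and a shift of indices, always with the same $K$ and $\Gamma$. The regions at the vertex are labelled $X_j$, $j\in\ZZ/3$, so that
\[
\phi_j:=\phi(X_j)=\pm\Tr KP_j=\pm\Tr P_{j+2}P_{j+1}.
\]
Replacing $X_1$ changes the consecutive terms $(P_0,P_1,P_2)$ to $(P_0,P_2,P_1')$, where $P_1'=P_2P_1P_2^{-1}$. Thus a region determines an involution up to conjugation by powers of $K$.

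Since $\phi$ is not identically zero, $K\neq\pm\mathrm{id}$. We normalise so that $K(z)=\omega z$ if $n<\infty$, and so that $K$ is a translation if $n=\infty$. In either case \emph{$K$ is a Euclidean isometry}.

\subsection{The chain of isometric circles}
If $P_j$ fixed $\infty$ we would have $\phi_j^2=\mu_n$, which does not happen at a vertex of $T$. So the lower left entry $c_j$ of $P_j$ is non-zero, and
\begin{equation}\label{P}
P_j(z)=o_j-\frac1{c_j^2(z-o_j)},\qquad o_j=P_j(\infty).
\end{equation}
Let $C_j$ be the circle with centre $o_j$ and radius $1/|c_j|$, and let $H_j\subset\HH^3$ be the hemisphere over it. We call $p=c_j(z-o_j)$ the \emph{$j$-coordinate}. In this coordinate $P_j$ is $p\mapsto-1/p$, and its action on $H_j$ projects vertically to $p\mapsto-\bar p$. The \emph{weight} $m_j=|c_j|^2$ depends only on the region $X_j$.

Since $P_{j+1}P_jP_{j-1}$ fixes $\infty$, we have $P_j(o_{j-1})=o_{j+1}$. Writing $d_j=o_{j+1}-o_j$ and $\zeta_j=c_jd_j$, this says that $c_j^2d_{j-1}d_j=1$. As $d_{j+3}=\omega d_j$, we deduce
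\begin{equation}\label{basic}
\zeta_j^2=\frac{d_j}{d_{j-1}},\quad (\zeta_0\zeta_1\zeta_2)^2=\omega,\quad
|d_j|^2=\frac{m_{j-1}}{m_jm_{j+1}},\quad |\zeta_j|^2=\frac{m_{j-1}}{m_{j+1}}.
\end{equation}
Define
\[
e_j=m_{j-1}+m_{j+1}-m_j,\qquad D=4m_{j-1}m_{j+1}-e_j^2=e_0e_1+e_1e_2+e_2e_0 .
\]
At most one $e_j$ is non-positive. We have $D>0$ exactly when the numbers $\sqrt{m_j}$ are the sides of a non-degenerate triangle. We then write $\alpha_j$ for the angle opposite $\sqrt{m_j}$. By \eqref{basic}, in this case $C_j$ and $C_{j+1}$ cross, and their radii at a crossing point make the angle $\alpha_{j-1}$.

\begin{lemma}\label{lem:large}
At a vertex where all $|\phi_j|\ge9$ we have $D<0$, and the largest weight and the largest $|\phi_j|$ belong to the same region. Moreover $|\zeta_j|$ is within a factor $2$ of $|\phi_{j-1}/\phi_{j+1}|$.
\end{lemma}

\begin{proof}
From \eqref{P}, $-\Tr P_1P_0=c_0/c_1+c_1/c_0+c_0c_1d_0^2$. Using \eqref{basic} and shifting indices, we get
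\[
|\phi_j|=S_j/\sqrt{m_{j-1}m_{j+1}},
\]
where $S_j$ is the modulus of a sum of three numbers of moduli $m_0,m_1,m_2$. Suppose that $m_2$ is the largest weight. Then $S_j\le3m_2$, so $|\phi_0|,|\phi_1|\ge9$ gives $m_0,m_1\le m_2/9$. Hence $D<0$ and $7/9\le S_j/m_2\le11/9$. Therefore $|\phi_i/\phi_j|$ is within a factor $11/7$ of $\sqrt{m_i/m_j}$, which gives the other assertions.
\end{proof}

Note that this proof does not use the $BQ$-conditions.

\subsection{The interval at a vertex}
We call $\phi$ \emph{generic} if $\zeta_j^2\notin\RR$ for every $j$ at every vertex of $T$. \emph{We assume this until the end of Section~\ref{sec:discrete}.} At each vertex choose the signs of the $c_j$ so that $\Re\zeta_j>0$, and put $\gamma_j=\arg\zeta_j$. Thus $0<|\gamma_j|<\pi/2$.

For $t\in\RR$ let $q_j(t)\in\CC$ be the point with $j$-coordinate
\begin{equation}\label{p}
p_j(t)=\zeta_j\,\frac{e_j+it}{2m_{j-1}} .
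\end{equation}
The radical axis of $C_j$ and $C_{j+1}$ has equation $2\Re(\bar p\zeta_j)=e_j/m_{j+1}$, so it is parametrised by $q_j$. To the left of this oriented line, $H_j$ is the higher of the two hemispheres. Two further facts follow by substitution from \eqref{basic}. First,
\begin{equation}\label{reflect}
q_{j-1}(t)\text{ has $j$-coordinate }-\overline{p_j(t)} .
\end{equation}
Second, the squared height of $H_j$ above $q_j(t)$ is
\begin{equation}\label{height}
\frac{1-|p_j(t)|^2}{m_j}=\frac{D-t^2}{4m_0m_1m_2}.
\end{equation}
So for $t^2\le D$ there is a point $\hat q_j(t)\in\overline H_j\cap\overline H_{j+1}$ above $q_j(t)$, and $P_j$ interchanges $\hat q_{j-1}(t)$ and $\hat q_j(t)$.

To the vertex $v$ we attach the possibly empty interval
\[
I_v=\{t\in\RR: t^2<D\text{ and }\Re p_j(t)\ge0\text{ for all }j\}.
\]
The number $\Re p_j(t)$ has the sign of $e_j-t\tan\gamma_j$, and vanishes at $t_j=e_j\cot\gamma_j$. Thus $t_j$ is an upper bound for $I_v$ if $\gamma_j>0$, and a lower bound if $\gamma_j<0$.

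\begin{lemma}\label{lem:tie}
If $t_j=t_{j+1}$ and $t_j^2\le D$, then $\phi_{j+2}\in[-2,2]$. If moreover $t_j^2=D$, then $\phi_{j+2}=\pm2$.
\end{lemma}

\begin{proof}
By \eqref{reflect}, the involutions $P_j$ and $P_{j+1}$ both fix $\hat q_j(t_j)$. If this point is in $\HH^3$, their product is elliptic. If it is in $\CC$, their product has derivative $1$ there.
\end{proof}

\subsection{Crossing an edge}
Let $vv'$ be an edge of $T$, with indices chosen so that passing from $v$ to $v'$ replaces $X_1$. We mark quantities at $v'$ by primes, keeping the subscripts $0,2$ for the two common regions and using $1$ for the new one.

Suppose for the moment that we keep the signs of $c_0,c_2$ chosen at $v$. Then the values of $\zeta$ at $v'$ for the common regions are $c_0(o_2-o_0)$ and $1/(c_2(o_2-o_0))$, that is,
\begin{equation}\label{flip}
\tilde\zeta_0=\zeta_0(1+\zeta_1^2),\qquad \tilde\zeta_2=\zeta_2/(1+\zeta_1^{-2}).
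\end{equation}
So $\zeta_j'=\pm\tilde\zeta_j$ for $j=0,2$, and \eqref{basic} gives
\begin{equation}\label{flip2}
\zeta_1'=1/\zeta_1,\qquad m_1m_1'=m_2^2\,|1+\zeta_1^2|^2\le(m_0+m_2)^2 .
\end{equation}
In particular $\gamma_1'=-\gamma_1$. Note also that if $\gamma_1>0$, then
\begin{equation}\label{left}
\delta_j:=\arg(\tilde\zeta_j/\zeta_j)\in(0,\pi),\qquad j=0,2.
\end{equation}

\begin{lemma}\label{lem:cross}
We have $q_0'(t_1')=q_0(t_1)$ and $q_2'(t_1')=q_2(t_1)$. Suppose that $t_1\in I_v$. Then:
\begin{enumerate}
\item $t_1'\in I_{v'}$ if and only if $\Re\tilde\zeta_0>0$ and $\Re\tilde\zeta_2>0$;
\item if $e_1'<0$, then $t_1'\in I_{v'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{reflect}, $q_0(t_1)=q_1(t_1)$. This point is the radical centre of $C_0,C_1,C_2$, so it equals $q_0'(t')$ for some real $t'$. Apply \eqref{reflect} to the circles $C_2$ and $C_3$, in both the old chain and the new chain $C_0,C_2,C_1',C_3$. We find $q_2'(t')=q_2(t_1)=q_1'(t')$. Applying it to $C_1'$ now gives $\Re p_1'(t')=0$, so $t'=t_1'$. This proves the first statement. It follows that
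\begin{equation}\label{match}
\zeta_j(e_j+it_1)\ \text{ is a positive multiple of }\ \tilde\zeta_j(e_j'+it_1'),\qquad j=0,2.
\end{equation}

Let $t_1\in I_v$. Then $t_1'^{\,2}<D'$ by \eqref{height}. Since $X_0,X_2\in\Sigma$, Lemma~\ref{lem:tie} gives $\Re p_j(t_1)>0$ for $j=0,2$. As $p_j'(t_1')=\pm p_j(t_1)$ according as $\zeta_j'=\pm\tilde\zeta_j$, we obtain (1).

For (2), suppose that $\gamma_1>0$; the other case follows by conjugating \eqref{flip} and \eqref{match}. Since $m_1'>m_0+m_2$, \eqref{flip2} gives $e_1>0$. Hence both $t_1=e_1\cot\gamma_1$ and $t_1'=-e_1'\cot\gamma_1$ are positive. Fix $j\in\{0,2\}$. The angles
\[
\beta=\arg(e_j+it_1),\qquad\beta'=\arg(e_j'+it_1')
\]
lie in $(0,\pi)$, so \eqref{left} and \eqref{match} force $\beta=\delta_j+\beta'$. Now $\gamma_j+\beta$ lies in $(-\pi/2,3\pi/2)$ and is an argument of $p_j(t_1)$, so it is less than $\pi/2$. Therefore
\[
-\pi/2<\gamma_j+\delta_j<\gamma_j+\beta<\pi/2 .
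\]
Thus $\Re\tilde\zeta_j>0$, and (1) applies.
\end{proof}

\subsection{The exceptional vertex}
In case (B), label the regions at $v_*$ by $X_0=0/1$, $X_1=1/1$, $X_2=U$.

\begin{lemma}\label{lem:fold}
At $v_*$ we have $C_{-1}=C_2$, with centre $0$. Moreover all $e_j>0$, $\gamma_0,\gamma_1>0$ and $t_0=t_1$.
\end{lemma}

\begin{proof}
Since $K$ is diagonal, $\phi_j^2=-\mu_nc_j^2o_j^2$. Hence $o_{-1}=o_2=0$. From $o_1=P_0(o_{-1})$ we get
\begin{equation}\label{sigma}
\sigma:=\frac{o_1}{o_0}=1-\frac{\mu_n}{2-x},\qquad
(\zeta_0^2,\zeta_1^2,\zeta_2^2)=\Bigl(\sigma-1,\frac{\sigma}{1-\sigma},-\frac\omega\sigma\Bigr).
\end{equation}
As $\Im x<0$ we have $\Im\sigma>0$, so $\gamma_0,\gamma_1>0$. The sides $|d_{-1}|,|d_0|,|d_1|$ of the non-degenerate triangle $0,o_0,o_1$ are proportional to the three weights by \eqref{basic}, so all $e_j>0$. Finally $q_0(t_0)$ and $q_0(t_1)$ are both the radical centre of $C_0,C_1$ and $C_{-1}=C_2$.
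\end{proof}

\section{Discreteness}\label{sec:discrete}

\begin{proposition}\label{prop:main}
In cases (A) and (B), if $\phi$ is generic then $\Gamma$ is discrete and geometrically finite.
\end{proposition}

Call a vertex $v$ of $T$ \emph{live} if $I_v\ne\emptyset$, and \emph{dead} otherwise. The proof has five steps.
\begin{enumerate}
\item Show that there are finitely many live vertices, and that arrows lead from every dead vertex to a live one.
\item Join the intervals $I_v$ into strings, and show by counting that one string is unobstructed.
\item Use this string to build a compact Euclidean surface from pieces of the disks bounded by the $C_j$.
\item Show that this surface embeds in $\CC/\langle K\rangle$.
\item Apply Poincar\'e's theorem to the polyhedron above it.
\end{enumerate}

\subsection{Step 1: Arrows}
If all $e_j\ge0$ at $v$, then $D>0$ and $0\in I_v$. So at a dead vertex exactly one $e_j$ is negative. Draw an arrow from this vertex along the edge which replaces $X_j$, the region of largest weight. In case (B) the vertex $v_*$ is live by Lemma~\ref{lem:fold}, so the arrows stay in $T$. By \eqref{flip2} the sum of the three weights strictly decreases along an arrow. Hence a path of arrows never backtracks.

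\begin{lemma}\label{lem:finite}
There are finitely many live vertices, and every path of arrows is finite.
\end{lemma}

\begin{proof}
Call $X\in\Sigma$ \emph{small} if $|\phi(X)|<9$. By Lemma~\ref{lem:proper} there are finitely many small regions. Let $X$ be one, labelled $X_2$ at some vertex, and put $B=P_1P_0$. This element is loxodromic, with eigenvalues $\lambda^{\pm1}$, $|\lambda|>1$.

Up to sign, the vertices along $\partial X$ carry the triples $(B^kP_0,B^{k+1}P_0,P_2)$, $k\in\ZZ$. The lower left entry of $B^kP_0$ is $a\lambda^k+b\lambda^{-k}$, where $ab=0$ only if $B$ fixes $\infty$ or $P_0(\infty)$. Since $P_0$ interchanges the fixed points of $B$, either alternative would make $B$, and hence $P_2=KB^{-1}$, fix $\infty$. So $ab\ne0$, and the weights of the neighbours of $X$ are asymptotic to positive multiples of $|\lambda|^{2|k|}$. Consequently, outside a finite segment of $\partial X$, the vertices of $T\cap\partial X$ have $D<0$ and their arrows point along $\partial X$ towards that segment.

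Together with Lemma~\ref{lem:large}, this proves the first assertion. It also shows that an infinite path of arrows would eventually stay away from all small regions. From then on, by Lemma~\ref{lem:large}, each step discards the region with largest $|\phi|$. The region just acquired cannot be the largest at the next vertex, as the path does not backtrack. So $|\phi|$ is bounded on infinitely many regions of $\Sigma$, contrary to Lemma~\ref{lem:proper}.
\end{proof}

\subsection{Step 2: Counting strings}
In the notation of Lemma~\ref{lem:cross}, call the edge $vv'$ \emph{open} if both $t_1\in I_v$ and $t_1'\in I_{v'}$, and \emph{blocked} if exactly one of these holds.

By Lemmas~\ref{lem:tie} and~\ref{lem:fold}, a non-empty $I_v$ has two distinct endpoints. An endpoint belonging to $I_v$ equals $t_j$ for just one $j\in\ZZ/3$, except that in case (B) the upper endpoint at $v_*$ may be $t_0=t_1$. Since $\gamma_1'=-\gamma_1$, an open edge joins the upper endpoint of one interval to the lower endpoint of the other. So the live vertices and open edges form finitely many disjoint finite paths, possibly single vertices, which we call \emph{strings}.

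Placed end to end, the intervals of a string leave one upper and one lower endpoint unused. Each of these two \emph{ends} is of one of three kinds:
\begin{itemize}
\item \emph{ideal}, if it is $\pm\sqrt D$;
\item \emph{blocked}, if it lies in $I_v$ and corresponds to a blocked edge;
\item \emph{folded}, if it is the upper endpoint $t_0=t_1$ at $v_*$ in case (B).
\end{itemize}

\begin{lemma}\label{lem:count}
Some string has no blocked end.
\end{lemma}

\begin{proof}
Let $k$ be the number of strings. The \emph{basin} of a string is the subtree consisting of the string and all paths of arrows ending on it. By Lemma~\ref{lem:finite}, $1\le k<\infty$ and each vertex of $T$ lies in exactly one basin. As $T$ is a tree, exactly $k-1$ of its edges lie in no basin.

We claim that a blocked edge $vv'$ is one of these. Say $t_1\in I_v$ and $t_1'\notin I_{v'}$. The edge is not open. It carries no arrow from $v$, because $v$ is live. It carries no arrow from $v'$, because then $e_1'<0$ and Lemma~\ref{lem:cross}(2) would give $t_1'\in I_{v'}$. This proves the claim.

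Each blocked edge accounts for exactly one blocked end. So the $k$ strings have at most $k-1$ blocked ends between them.
\end{proof}

\subsection{Step 3: The faces}
Fix a string as in Lemma~\ref{lem:count}. Its lower end is ideal, and its upper end is ideal or folded.

A region $X$ which meets the string does so in consecutive vertices. Choose one of its circles. By Lemma~\ref{lem:cross}(1), the normalised coordinate $p$ of this circle is the same at all these vertices. By the first statement of that lemma, the segments $p_j(\overline I_v)$ belonging to $X$ join up to form a polygonal arc in the closed unit disk. The arc has direction $i\zeta_j$, so $\Im p$ strictly increases along it. It turns left at each break by \eqref{left}, and $\Re p>0$ except possibly at its endpoints. If $X$ appears or disappears across an open edge, the corresponding endpoint is on the imaginary axis.

Let $F_X$ be the union of the horizontal segments $[-\bar p,p]$, for $p$ on this arc, enlarged at the ends of the string as follows.
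\begin{itemize}
\item At an upper (lower) ideal end we have $|p|=1$. For each of the three regions there, add the part of the unit disk above (below) the extreme segment.
\item At a folded end the arcs for $X_0,X_1$ finish on the imaginary axis, and $q_{-1}=q_0=q_1$ at $t=t_0$. So $q_2=Kq_1$, and $p=p_2(t_0)$ satisfies $p=-\omega\bar p$. Since $\Re p>0$, we get $\arg p=(\psi-\pi)/2$. Add to $F_U$ the triangle with vertices $-\bar p,p,0$. It lies above the last segment and has angle $\psi$ at $0$.
\end{itemize}
Each $F_X$ is a closed topological disk invariant under $p\mapsto-\bar p$. We regard it as a subset of the $z$-plane, and call these sets and their images under $\langle K\rangle$ the \emph{faces}.

Glue the faces abstractly along the segments $q_j(\overline I_v)$, and in the folded case also along the radial sides of the added triangles. Let $N_0$ be the quotient by $\langle K\rangle$. By \eqref{reflect}, for each parameter value the three horizontal segments form a loop in $N_0$, and these loops sweep out an annulus. So $N_0$ is an annulus if both ends are ideal. It is a disk with a cone point of angle $\psi$ if one end is folded.

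The Euclidean structure on $N_0$ has no other singularity. Indeed, an open edge gives two interior vertices, at each of which three corners meet. A fold gives one at which four corners meet, coming from $C_{-1},C_0,C_1,C_2$. Every one of these corners has angle less than $\pi$. For the corners of $F_U$ at the fold this is because $e_2>0$, so that $0$ lies to the left of the line $p_2$. In each case the corners close up round a point of the plane, so their total angle is a positive multiple of $2\pi$. Being less than $4\pi$, it is $2\pi$.

\subsection{Step 4: The faces do not overlap}

\begin{lemma}\label{lem:embed}
The natural map $N_0\to\CC/\langle K\rangle$ is an embedding.
\end{lemma}

\begin{proof}
We enlarge $N_0$ to a complete surface. Define the \emph{excess} of a boundary corner to be its interior angle minus $\pi$.

Each ideal end gives a boundary component made of three convex circular arcs. Near the point where the arcs of $C_j,C_{j+1}$ meet, $N_0$ looks like the union of the two disks, so the excess is $\alpha_{j-1}$. By Lemma~\ref{lem:tie} at most one of the arcs reduces to a point, and then two corners merge and their excesses add. Subdivide the arcs, and attach to each piece the region between it and the tangents at its endpoints. The boundary component becomes polygonal. Its positive excesses are each less than $\pi$ and have sum $\pi$, and they are separated by corners of negative excess. In particular its total excess $\Theta$ is less than $\pi$.

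The holonomy of the boundary is $K^{\pm1}$, so $\Theta\equiv\pm\psi\pmod{2\pi}$. If $N_0$ is an annulus, the two values of $\Theta$ sum to zero by Gauss--Bonnet. Both therefore lie in $(-\pi,\pi)$, and they are $\psi$ and $-\psi$. If $N_0$ is a disk, Gauss--Bonnet gives $\Theta=-\psi$.

Suppose that a boundary component has at least two corners, one of them with excess $\epsilon\in(0,\pi)$. Along the two sides at this corner, attach a triangle with included angle $\pi-\epsilon$. The corner becomes a regular interior point, and $\epsilon$ is passed in two positive parts to the neighbouring corners. This reduces the number of corners, preserves $\Theta$, and does not increase the sum of the positive excesses. The first such move makes that sum less than $\pi$. So we can continue until one of two things happens.
\begin{itemize}
\item No excess is positive. Attach a half-infinite rectangular strip to each side, and fill the gaps at the corners with infinite sectors.
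\item A single corner remains, with excess $\Theta=\psi>0$. Attach by its base an isosceles triangle with apex angle $\psi$, and identify its two equal sides. The corner becomes regular, and the apex is a cone point of angle $\psi$.
\end{itemize}

The resulting surface $N\supset N_0$ is complete. If $n=\infty$ it is a Euclidean annulus with holonomy $K$. If $n<\infty$ it is a plane with a single cone point, of angle $2\pi/n$ and with holonomy $K$. So its universal cover, or respectively its $n$-fold branched cover, develops isometrically onto $\CC$. This identifies $N$ with $\CC/\langle K\rangle$.
\end{proof}

\subsection{Step 5: The polyhedron}
Define $h\colon\CC\to[0,\infty)$ on each face to be the height of the corresponding hemisphere, and put $h=0$ elsewhere. By Lemma~\ref{lem:embed} and \eqref{height}, $h$ is well defined and continuous. Let $E$ be the set of points of $\HH^3$ on or above its graph.

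Along each side of a face, the face lies on the side of the radical axis where its own hemisphere is higher. So near any boundary point, $E$ is the common exterior of at most three hemispheres. Being closed, connected and locally convex, $E$ is a convex polyhedron. It is $K$-invariant and has finitely many faces modulo $K$.

Form $M$ from $E/\langle K\rangle$ by folding each face onto itself by its involution. For each vertex $v$ of the string, the three edges $\hat q_j(I_v)$ are identified in a cycle. The return map is trivial, because $P_3P_2P_1=K$. The dihedral angles are $\pi-\alpha_0,\pi-\alpha_1,\pi-\alpha_2$, with sum $2\pi$. Hence these edges are non-singular in $M$. The fold lines of the faces have cone angle $\pi$, as does the line over the radial side of $F_U$ if there is a folded end. If $n<\infty$, the axis of $K$ has cone angle $2\pi/n$. So $M$ is a hyperbolic orbifold.

All the identifications preserve Euclidean height, whose logarithm is therefore a $1$-Lipschitz function on $M$. A path of finite length thus stays between two positive heights. The part of $E/\langle K\rangle$ between these heights is complete, and meets the faces in a compact set. Hence $M$ is complete.

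These are the hypotheses of Poincar\'e's polyhedron theorem, see \cite{EP}. The group generated by $K$ and the face pairings, which is $\Gamma$, is therefore discrete, and $M=\HH^3/\Gamma$. Intersecting $E$ with a vertical wedge or slab which is fundamental for $\langle K\rangle$ gives a finite sided convex fundamental polyhedron. This proves Proposition~\ref{prop:main}. \qed

\section{Identifying the Bowditch sets}\label{sec:main}

\subsection{Bowditch's conjecture}
Let $\Lambda_n$ be the group generated by three involutions $P_0,P_1,P_2$ with the relation $(P_2P_1P_0)^n=1$, omitted if $n=\infty$. It is the fundamental group of the hyperbolic orbifold of signature $(0;2,2,2,n)$. By Section~\ref{sec:inv}, a Markoff map with invariant $\mu_n$ determines a representation of $\Lambda_n$. We call the map \emph{quasifuchsian} if this representation is quasiconformally conjugate to a Fuchsian uniformisation of the orbifold. For $n=\infty$ this is the usual notion for punctured torus groups.

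\begin{theorem}\label{thm:bow}
Let $3\le n\le\infty$. A Markoff map with invariant $4\sin^2(\pi/n)$ is $BQ$ on $\Omega$ if and only if it is quasifuchsian.
\end{theorem}

\begin{proof}
In a Fuchsian uniformisation each $\phi(X)$ is the trace of a product of two distinct half-turns of $\HH^2$, so is real and of modulus greater than $2$. By Lemma~\ref{lem:proper} the corresponding translation lengths tend to infinity. Quasiconformal conjugacy changes lengths by a bounded factor, so quasifuchsian maps are $BQ$.

For the converse, consider the connected manifold
\[
Z=\{(\zeta_0,\zeta_1,\zeta_2)\in\CC^3:\zeta_0\zeta_1\zeta_2=e^{i\psi/2}\}.
\]
Given a point of $Z$, extend the $\zeta_j$ periodically and put
\[
o_0=0,\quad d_0=1,\quad d_j=\zeta_j^2d_{j-1},\quad o_{j+1}=o_j+d_j,\quad c_j=\zeta_j/d_j .
\]
Define $P_j$ by \eqref{P}. Then $P_2P_1P_0$ sends $\infty,o_{-1},o_0$ to $\infty,o_2,o_3$, so it is a Euclidean motion with derivative $\omega$. We obtain a holomorphic family of representations of $\Lambda_n$. By \eqref{basic} it contains, up to conjugacy, the representation of every $BQ$ map with invariant $\mu_n$, and in particular a Fuchsian one.

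By \eqref{flip} and \eqref{flip2}, crossing an edge changes the triple $(\zeta_j^2)$ birationally. So at every vertex each $\zeta_j^2$ is a non-constant rational function on $Z$, and the generic points form a residual set. The $BQ$ points form an open set by Lemma~\ref{lem:proper}. By Proposition~\ref{prop:main} and Lemma~\ref{lem:dense}, all of them are discrete, faithful and geometrically finite, with the same parabolic elements as the Fuchsian representation. They are quasifuchsian by (K3).
\end{proof}

\subsection{The diagonal and Riley slices}
Put $\kappa=e^{i\pi/n}$ and
\[
K_0=\begin{pmatrix}\kappa&1\\0&\kappa^{-1}\end{pmatrix},\qquad
K_1=\begin{pmatrix}\kappa&0\\x-\kappa^2-\kappa^{-2}&\kappa^{-1}\end{pmatrix},
\]
so that $\Tr K_0K_1=x$. These define a representation of $\ZZ_n*\ZZ_n$ into $PSL(2,\CC)$, where $\ZZ_\infty=\ZZ$. Denote its image by $G_n(x)$. Let $\R_n$ be the set of $x$ for which it is discrete, faithful and geometrically finite, with no parabolics other than conjugates of powers of $K_0,K_1$. This set is open by (K3), and contains all large $x$ by Klein's combination theorem. The set $\R_\infty$ is the Riley slice, whose usual parameter is $x-2$.

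\begin{theorem}\label{thm:slice}
For $3\le n\le\infty$ we have $\B_n=\R_n$.
\end{theorem}

\begin{proof}
The reducible parameters $x=2$ and $x=2-\mu_n$ lie in neither set, and we exclude them. Take the involutions for $\phi_{n,x}$ at $v_*$. Since $\Tr(KP_0KP_0^{-1})=2-\phi_0^2=x$, we may identify $K_0,K_1$ with $K,P_0KP_0^{-1}$ in $PSL(2,\CC)$. As $\phi_2=0$, the group $\langle P_0,P_1\rangle$ has order four, and $P_1P_0$ conjugates $K$ to $K^{-1}$. It follows that $G_n(x)$ is normal in $\Gamma$, with quotient a quotient of $\ZZ_2\times\ZZ_2$. The same relations express the square of any word in the $P_j$ as a word in $K_0,K_1$. So for each $r/s\in\Omega_*$ there is an element $V_{r/s}\in\ZZ_n*\ZZ_n$, independent of $x$, with trace $\pm(\phi_{n,x}(r/s)^2-2)$; compare \cite[Section 5]{STY}.

Let $x\in\R_n$. By \eqref{degree} the trace of $V_{r/s}$ is non-constant. If $\phi_{n,x}(r/s)$ were in $[-2,2]$, then $V_{r/s}$ would be elliptic of infinite order at nearby points of $\R_n$, which is impossible. Again by \eqref{degree}, elements $V_{r/s}$ with different denominators are not conjugate. So by (K3) only finitely many have trace below any given bound. Hence $\R_n\subset\B_n$.

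For the reverse inclusion, first let $n<\infty$. By \eqref{sigma}, \eqref{flip} and \eqref{flip2}, each $\zeta_j^2$ at each vertex of $\TT_*$ is a rational function of $x$. We claim that it is non-constant. At $v_*$ this is clear from \eqref{sigma}. At another vertex, Lemma~\ref{lem:large} and \eqref{degree} show that $|\zeta_j|$ tends to $0$ or $\infty$ as $x\to\infty$, unless $X_{j-1}$ and $X_{j+1}$ have the same denominator. In that case they are $0/1$ and $1/1$, and $\zeta_j^2=-\sigma/\omega$ by \eqref{flip2}. This proves the claim.

The generic parameters are therefore residual. Proposition~\ref{prop:main} shows that $\Gamma$, and hence $G_n(x)$, is discrete and geometrically finite for a residual set of $x\in\B_n$ with $\Im x<0$. By complex conjugation the same holds for $\Im x>0$. Since $\B_n$ is open by Lemma~\ref{lem:proper}, Lemma~\ref{lem:dense} gives $\B_n\subset\R_n$.

Finally let $x\in\B_\infty$. With suitable choices of roots, $\phi_{n,x}\to\phi_{\infty,x}$ as $n\to\infty$. So $x\in\B_n=\R_n$ for all large $n$, by Lemma~\ref{lem:proper}. By (K1), $G_\infty(x)$ is discrete. The representation is faithful for all but countably many $x$, and $\B_\infty$ is open, so (K1) also shows that it is faithful throughout $\B_\infty$. By (K4), $\B_\infty$ lies in the interior of $\overline{\R_\infty}$, which is $\R_\infty$.
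\end{proof}

\begin{corollary}\label{cor:diag}
The representation of $F_2$ with $\Tr X=\Tr Y=\Tr XY=x$ is Schottky if and only if $x\in\B_3$, that is, if and only if the Markoff map with initial triple $(\sqrt{2-x},0,\sqrt{x+1})$ is $BQ$ on $\QQ\cap[0,1]$.
\end{corollary}

\begin{proof}
Neither condition holds at the reducible parameters $x=2,-1$. Otherwise the representation is given by $X=K_0K_1$, $Y=K_1K_0$ with $n=3$, and these words generate a subgroup of index three in $\ZZ_3*\ZZ_3$. By \cite[Corollary 4.3]{STY}, the representations of the two groups are discrete and faithful for the same values of $x$. Geometrical finiteness and the absence of parabolics are unaffected by passing to finite index. So the Schottky parameters are the points of $\R_3=\B_3$.
\end{proof}

\begin{remark}
This is consistent with the finding in \cite{STY} that the $BQ$-conditions for $(x,x,x)$ itself do not imply discreteness. That triple has invariant $3x^2-x^3$, so its element $K$ is usually loxodromic. Our weights are defined only when $K$ is a Euclidean isometry, and Steps 4 and 5 also need its rotation angle to be $2\pi/n$.
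\end{remark}

\begin{thebibliography}{99}

\bibitem{Ak} H. Akiyoshi. Towards the variation of Jorgensen's theory for the torus with a single cone point. \emph{RIMS K\^oky\^uroku} 1936.

\bibitem{ASWY} H. Akiyoshi, M. Sakuma, M. Wada and Y. Yamashita. \emph{Punctured torus groups and $2$-bridge knot groups I}. Lecture Notes in Math. 1909, Springer, 2007.

\bibitem{Bers} L. Bers. Holomorphic families of isomorphisms of M\"obius groups. \emph{J. Math. Kyoto Univ.} 26, 73--76, 1986.

\bibitem{Bow} B. H. Bowditch. Markoff triples and quasifuchsian groups. \emph{Proc. London Math. Soc.} 77, 697--736, 1998.

\bibitem{CMS} D. Chasteen-Boyd, S. Maloni and S. Schlich. Dynamics and geometry of character varieties for surface groups. arXiv:2607.06473, 2026.

\bibitem{EMS} A. Elzenaar, G. Martin and J. Schillewaert. Concrete one complex dimensional moduli spaces of hyperbolic manifolds and orbifolds. arXiv:2204.11422, 2022.

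\bibitem{EP} D. B. A. Epstein and C. Petronio. An exposition of Poincar\'e's polyhedron theorem. \emph{Enseign. Math.} 40, 113--170, 1994.

\bibitem{J1} T. J\o rgensen. On discrete groups of M\"obius transformations. \emph{Amer. J. Math.} 98, 739--749, 1976.

\bibitem{J2} T. J\o rgensen. Compact $3$-manifolds of constant negative curvature fibering over the circle. \emph{Ann. of Math.} 106, 61--72, 1977.

\bibitem{J3} T. J\o rgensen. On pairs of once-punctured tori. In \emph{Kleinian groups and hyperbolic $3$-manifolds}, London Math. Soc. Lecture Note Ser. 299, 183--207, 2003.

\bibitem{JK} T. J\o rgensen and P. Klein. Algebraic convergence of finitely generated Kleinian groups. \emph{Quart. J. Math. Oxford} 33, 325--332, 1982.

\bibitem{KS} L. Keen and C. Series. The Riley slice of Schottky space. \emph{Proc. London Math. Soc.} 69, 72--90, 1994.

\bibitem{LX} J. Lee and B. Xu. Bowditch's Q-conditions and Minsky's primitive stability. \emph{Trans. Amer. Math. Soc.} 373, 1265--1305, 2020.

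\bibitem{Mar} A. Marden. The geometry of finitely generated Kleinian groups. \emph{Ann. of Math.} 99, 383--462, 1974.

\bibitem{MT} K. Matsuzaki and M. Taniguchi. \emph{Hyperbolic manifolds and Kleinian groups}. Oxford Univ. Press, 1998.

\bibitem{NT} S. P. K. Ng and S. P. Tan. The complement of the Bowditch space in the $SL(2,\CC)$ character variety. \emph{Osaka J. Math.} 44, 247--254, 2007.

\bibitem{OM} K. Ohshika and H. Miyachi. Uniform models for the closure of the Riley slice. \emph{Contemp. Math.} 510, 249--306, 2010.

\bibitem{Ser} C. Series. Primitive stability and Bowditch's BQ-condition are equivalent. arXiv:1901.01396, 2019.

\bibitem{STY} C. Series, S. P. Tan and Y. Yamashita. The diagonal slice of Schottky space. arXiv:1409.6863, 2014.

\bibitem{Sul} D. Sullivan. Quasiconformal homeomorphisms and dynamics II: structural stability implies hyperbolicity for Kleinian groups. \emph{Acta Math.} 155, 243--260, 1985.

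\bibitem{TWZ} S. P. Tan, Y. L. Wong and Y. Zhang. Generalized Markoff maps and McShane's identity. \emph{Adv. Math.} 217, 761--813, 2008.

\end{thebibliography}
\end{document}
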